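\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{Thm}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Maintheorem}{Theorem}
\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\newtheorem{Maincorollary}[Maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}

\begin{document}

\title{A Structure Theorem for Multiplicative Functions with Approximate Recurrences and a Conjecture of K\'atai}
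\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the multiplicative functions that satisfy a linear recurrence up to a small error, without any assumption on their size. In particular, we prove the following conjecture of K\'atai, which for the first difference is due to Wirsing (pointwise) and Klurman (in mean).
\begin{Thm}
Let $f\colon\N\to\C$ be multiplicative and let $a_0,\ldots,a_k\in\C$ be not all zero. Suppose $a_0f(n)+\cdots+a_kf(n+k)$ tends to zero in mean (respectively, pointwise). Then either $f$ tends to zero in mean (respectively, pointwise), or $f(n)=n^sF(n)$, where $0\le\operatorname{Re}s<k$ and $F$ is a periodic solution of the recurrence.
\end{Thm}
The proof combines Tao's theorem on two-point correlations with a structure theorem that needs information only along a sequence of scales.
\begin{Thm}
Let $f\colon\N\to\C$ be multiplicative, put $f(n)=0$ for $n\le0$, and let $a_0\ne0$. If
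\[
\liminf_{x\to\infty}\frac{\sum_{n\le x}|a_0f(n)+\cdots+a_kf(n-k)|}{\sum_{n\le x}|f(n)|}=0,
\]
then $f(n)=n^\sigma g(n)F(n)$, where $\sigma$ is real, $g$ is completely multiplicative of modulus one, and $F$ is periodic.
\end{Thm}
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the stability of a classical rigidity phenomenon: very few sequences are both multiplicative and linearly recurrent.

Let $\N=\{1,2,\ldots\}$. A function $f\colon\N\to\C$ with $f(1)=1$ is \emph{multiplicative} if $f(mn)=f(m)f(n)$ whenever $\gcd(m,n)=1$, and \emph{completely multiplicative} if the restriction on $m,n$ can be dropped. We call a multiplicative function \emph{elementary} if it has the form $n^sF(n)$ with $s\in\C$ and $F$ periodic. For a polynomial $P(X)=a_0+a_1X+\cdots+a_kX^k$ we write
\[
P(E)f(n):=a_0f(n)+a_1f(n+1)+\cdots+a_kf(n+k).
\]
By work of S\'ark\"ozy \cite{Sa} and of Heppner and Maxsein \cite{HM}, if $a_0a_k\neq0$ then every multiplicative solution of $P(E)f=0$ is elementary. B\'ezivin \cite{Be} and Bell, Bruin and Coons \cite{BBC} obtained analogous results for recurrences with polynomial coefficients. To discuss approximate solutions we need a notion of smallness.

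\begin{Definition}
Let $1\le\alpha<\infty$. A function $u\colon\N\to\C$ is \emph{$\alpha$-null} if
\[
\lim_{x\to\infty}\frac1x\sum_{n\le x}|u(n)|^\alpha=0.
\]
It is \emph{$\infty$-null} if $u(n)\to0$ as $n\to\infty$.
\end{Definition}

For $P(X)=X-1$ the approximate solutions are known. The case $\alpha=\infty$ of the next theorem is due to Wirsing and, independently, to Tang and Shao \cite{WTS} (see also \cite{WZ}). The case $\alpha=1$ is due to Klurman \cite{Kl}.

\begin{Theorem}[\cite{WTS,Kl}]\label{thm:known}
Let $\alpha\in\{1,\infty\}$ and let $f$ be multiplicative. If $f(n+1)-f(n)$ is $\alpha$-null, then either $f$ is $\alpha$-null or $f(n)=n^s$ with $0\le\operatorname{Re}s<1$.
\end{Theorem}

Theorem \ref{thm:known} is the first-order case of a conjecture that grew out of K\'atai's work on multiplicative functions with regularity properties; see \cite{Ka83} and the survey \cite{Ka00}.

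\begin{Conjecture}[K\'atai]\label{conj}
Let $\alpha\in\{1,\infty\}$, let $P\in\C[X]$ be non-zero and let $f$ be multiplicative. If $P(E)f$ is $\alpha$-null, then either $f$ is $\alpha$-null, or $f(n)=n^sF(n)$ with $0\le\operatorname{Re}s<\deg P$ and $P(E)F=0$.
\end{Conjecture}

Indlekofer and K\'atai \cite{IK} studied the companion problem in which the means of $|P(E)f|^\alpha$ are bounded or slowly growing. Roughly speaking, they showed that $f$ is $n^s$ times a solution of the recurrence unless $|f|^\alpha$ obeys the same bound. Results of this type give no information about, for instance, functions of modulus one. To our knowledge, Conjecture \ref{conj} has remained open for general $P$.

We prove the conjecture by comparing the error in the recurrence with the size of $f$ itself.

\begin{Definition}
Fix $1\le\alpha\le\infty$. For $u\colon\N\to\C$ and $x\ge1$ let
\[
\|u\|_x:=\Big(\sum_{n\le x}|u(n)|^\alpha\Big)^{1/\alpha},
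\]
which for $\alpha=\infty$ is to be read as $\max_{n\le x}|u(n)|$. We extend every function on $\N$ by zero to the integers $n\le0$, and define the \emph{backward shift} by $Tu(n):=u(n-1)$.
\end{Definition}

Our first main result applies even if the recurrence is nearly satisfied only on a very sparse set of scales.

\begin{Maintheorem}[Structure theorem]\label{thm:A}
Let $1\le\alpha\le\infty$, let $P\in\C[X]$ satisfy $P(0)\ne0$, and let $f$ be multiplicative. If
\begin{equation}\label{eq:liminf}
\liminf_{x\to\infty}\frac{\|P(T)f\|_x}{\|f\|_x}=0,
\end{equation}
then there are $\sigma\in\R$, a completely multiplicative function $g$ with $|g|=1$, and a periodic multiplicative function $F$ such that
\[
f(n)=n^\sigma g(n)F(n)\qquad\text{for all }n\in\N.
\]
\end{Maintheorem}

\begin{Example}
Let $B\subset\N$ be a non-periodic set whose indicator function is multiplicative, such as the set of sums of two squares. Take $\alpha=1$ and $P(X)=1-X^h$ with $h\in\N$. Theorem \ref{thm:A} gives $c>0$ such that, for every $x\ge1$, at least a proportion $c$ of the elements $n\le x$ of $B$ satisfy $n-h\notin B$.
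\end{Example}

Under hypothesis \eqref{eq:liminf} the function $f$ need not be elementary (see Example \ref{ex:MRT}). It is elementary if the error is small at all large scales.

\begin{Maintheorem}[Dichotomy theorem]\label{thm:B}
Let $1\le\alpha\le\infty$ and $\gamma\in\R$, let $P\in\C[X]$ be non-zero, and let $f$ be a multiplicative function with
\begin{equation}\label{eq:lim}
\|P(T)f\|_x=o\big(\|f\|_x+\|n^\gamma\|_x\big)\qquad(x\to\infty).
\end{equation}
Then either
\begin{enumerate}
\item[(i)] $\|f\|_x=o(\|n^\gamma\|_x)$, or
\item[(ii)] $f(n)=n^sF(n)$, where $\operatorname{Re}s\ge\gamma$, the function $F$ is periodic, and $P(T)F(n)=0$ for all $n>\deg P$.
\end{enumerate}
\end{Maintheorem}

From Theorem \ref{thm:B} we obtain an exact description of the approximate solutions. A periodic function $F\not\equiv0$ can be written uniquely as a finite sum $F(n)=\sum_\zeta c_\zeta\zeta^n$ over roots of unity $\zeta$, with all $c_\zeta\ne0$. Let $\mu_P(F)$ be the smallest order of vanishing of $P$ at the $\zeta$ occurring in this sum. Then $\mu_P(F)\le\deg P$, and $\mu_P(F)\ge1$ if and only if $P(E)F=0$.

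\begin{Maincorollary}\label{cor:C}
Let $1\le\alpha\le\infty$, let $P\in\C[X]$ be non-zero, and let $f$ be a multiplicative function that is not $\alpha$-null. The following are equivalent:
\begin{itemize}
\item $P(E)f$ is $\alpha$-null;
\item $f(n)=n^sF(n)$, with $F$ periodic and $0\le\operatorname{Re}s<\mu_P(F)$.
\end{itemize}
In particular, Conjecture \ref{conj} is true.
\end{Maincorollary}

Since Theorem \ref{thm:B} tolerates a small relative error, the coefficients may also vary.

\begin{Maincorollary}\label{cor:D}
Let $1\le\alpha\le\infty$. Suppose $a_j(n)\to a_j$ as $n\to\infty$ for $0\le j\le k$, and that $P(X)=\sum_ja_jX^j$ is non-zero. If $f$ is multiplicative and $\sum_ja_j(n)f(n+j)$ is $\alpha$-null, then either $f$ is $\alpha$-null, or $f(n)=n^sF(n)$ with $\operatorname{Re}s\ge0$, $F$ periodic and $P(E)F=0$.
\end{Maincorollary}

After division by a power of $n$, every non-trivial recurrence with polynomial coefficients has convergent coefficients of this kind. Corollary \ref{cor:D} is therefore a stability counterpart of the results of \cite{Be,BBC}.

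\paragraph{Structure of the paper:}
Section \ref{sec:prelim} collects facts about the norms $\|\cdot\|_x$ and states the results we quote. Section \ref{sec:structure} contains the proof of Theorem \ref{thm:A}, which uses no analytic number theory. In Section \ref{sec:dichotomy} we identify the factor $g$ and prove Theorem \ref{thm:B}. Corollaries \ref{cor:C} and \ref{cor:D} are derived in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\alpha\in[1,\infty]$ is fixed and $1/\infty=0$. We write $n^s$ also for the function $n\mapsto n^s$. Implied constants may depend on all fixed data, but not on $x$ or $n$.

\subsection{Shifts, dilations and norms}

For $m\in\N$ define
\[
S_mu(n):=\begin{cases}u(n/m)&\text{if }m\mid n,\\0&\text{otherwise,}\end{cases}
\qquad\qquad D_mu(n):=u(\lfloor n/m\rfloor).
\]
Then $D_m=(1+T+\cdots+T^{m-1})S_m$, and
\begin{equation}\label{eq:relations}
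T^mS_m=S_mT,\qquad (1-T)D_m=S_m(1-T),\qquad D_mD_l=D_{ml}.
\end{equation}
Neither $T$ nor $S_m$ increases $\|\cdot\|_x$. Since $D_m$ repeats each value $m$ times,
\begin{equation}\label{eq:Dnorm}
m^{1/\alpha}\|u\|_{x/m-1}\le\|D_mu\|_x\le m^{1/\alpha}\|u\|_{x/m}\qquad(x\ge2m).
\end{equation}

We also use the \emph{logarithmic seminorm}
\[
\|v\|_{\log}:=\limsup_{x\to\infty}\frac1{\log x}\sum_{n\le x}\frac{|v(n)|}{n}.
\]
By partial summation it is at most $\limsup_x\frac1x\sum_{n\le x}|v(n)|$. On bounded functions it is invariant under shifts and satisfies $\|v(a\,\cdot)\|_{\log}\le a\|v\|_{\log}$ for $a\in\N$.

\begin{Lemma}\label{lem:norms}
Let $u,v\colon\N\to\C$ and $\sigma\in\R$.
\begin{enumerate}
\item[(a)] If $v(n)\to0$, then $\|vu\|_x\le\eta\|u\|_x+O_\eta(1)$ for every $\eta>0$. If moreover $\|u\|_x\to\infty$, then $\|vu\|_x=o(\|u\|_x)$.
\item[(b)] We have $\|n^\sigma\|_{x+1}\ll\|n^\sigma\|_x$. If $F\not\equiv0$ is periodic, then $\|n^\sigma F\|_x\asymp\|n^\sigma\|_x$ for large $x$.
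\item[(c)] If $\|n^\sigma\|_x\to\infty$ and $\|n^\sigma v\|_x=o(\|n^\sigma\|_x)$, then $\|v\|_{\log}=0$.
\item[(d)] The function $u$ is $\alpha$-null if and only if $\|nu\|_x=o(\|n\|_x)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (a), separate the finitely many $n$ with $|v(n)|>\eta$. Part (b) holds because $(n+j)^\sigma\asymp n^\sigma$ for each fixed $j\ge0$.

In (c) we must have $\sigma>-1/\alpha$, or else $\sigma=-1/\alpha$ and $\alpha<\infty$. In the first case $\|n^\sigma\|_x\asymp x^{\sigma+1/\alpha}$, and H\"older's inequality gives
\[
\sum_{x/2<n\le x}|v(n)|\ll x^{1-1/\alpha-\sigma}\|n^\sigma v\|_x=o(x).
\]
Summing over dyadic intervals shows that $v$ is $1$-null, so $\|v\|_{\log}=0$. In the second case H\"older's inequality gives
\[
\sum_{n\le x}\frac{|v(n)|}n\le\Big(\sum_{n\le x}\frac{|v(n)|^\alpha}n\Big)^{1/\alpha}\Big(\sum_{n\le x}\frac1n\Big)^{1-1/\alpha}=o(\log x).
\]

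For (d), a dyadic decomposition shows that each of the two conditions holds if and only if the $\ell^\alpha$ norm of $u$ on $(x/2,x]$ is $o(x^{1/\alpha})$.
\end{proof}

\subsection{The pretentious distance and Tao's theorem}

For multiplicative functions $g,h$ bounded in modulus by $1$, put
\[
\D(g,h;x):=\Big(\sum_{p\le x}\frac{1-\operatorname{Re}g(p)\overline{h(p)}}p\Big)^{1/2},
\]
where $p$ runs over the primes and $x=\infty$ is allowed. This is the distance of Granville and Soundararajan \cite{GS}. It is non-decreasing in $x$, obeys the triangle inequality, and satisfies $\D(g^\ell,h^\ell;x)\le\ell\,\D(g,h;x)$ for $\ell\in\N$.

We need the following special case of Tao's two-point theorem.

\begin{Theorem}[{\cite[Theorem 1.3]{Ta}}]\label{thm:tao}
For each $q\in\N$ there is $A\ge1$ with the following property. Let $x\ge A$ and let $g$ be multiplicative with $|g|\le1$. Suppose $\D(g,\chi n^{it};x)^2\ge A$ for all Dirichlet characters $\chi$ of modulus at most $A$ and all real $t$ with $|t|\le Ax$. Then
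\[
\Big|\sum_{1<n\le x}\frac{g(qn+1)\overline{g(qn+q+1)}}n\Big|\le\frac12\log x.
\]
\end{Theorem}

When the conclusion of Theorem \ref{thm:tao} fails, one obtains $\chi$ and $t$ depending on $x$. The next lemma removes this dependence. It is of a standard type, going back to Elliott \cite{El} (cf.\ \cite{Kl,TaEDP}); a proof is given in the Appendix.

\begin{Lemma}\label{lem:fixed}
Let $g$ be multiplicative with $|g|\le1$, and let $A\ge1$. Suppose that for every large $x$ there are a Dirichlet character $\chi_x$ of modulus at most $A$ and a real $t_x$ with $|t_x|\le Ax$ such that $\D(g,\chi_xn^{it_x};x)^2\le A$. Then $\D(g,\chi n^{it};\infty)<\infty$ for some Dirichlet character $\chi$ and some $t\in\R$.
\end{Lemma}

Finally, we recall the Tur\'an--Kubilius inequality \cite[Chapter III.3]{Te}. If $w$ is a real additive function and $x\ge2$, then there is $M_x\in\R$ such that
\begin{equation}\label{eq:TK}
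\frac1x\sum_{n\le x}|w(n)-M_x|^2\le C\sum_{p^j\le x}\frac{w(p^j)^2}{p^j},
\end{equation}
where $C$ is an absolute constant.

\section{The structure theorem}\label{sec:structure}

We prove Theorem \ref{thm:A} in three steps. In Subsection \ref{sub:period} we replace $P$ by $1-X^q$ for a suitable $q$. In Subsection \ref{sub:profiles} we show that the restrictions of $f$ to the residue classes modulo $q$ are, approximately, scalar multiples of dilates of one function. In Subsection \ref{sub:proofA} we compare these dilates and obtain exact identities for $f$.

Throughout this section $f$ is multiplicative, $P$ has degree $k$ and satisfies $P(0)\ne0$, and $x_i\to\infty$ is a sequence along which $\|P(T)f\|_{x_i}/\|f\|_{x_i}\to0$. For $u\colon\N\to\C$ set
\[
\|u\|_*:=\limsup_{i\to\infty}\frac{\|u\|_{x_i}}{\|f\|_{x_i}}\in[0,\infty],
\]
and write $u\approx v$ if $\|u-v\|_*=0$. Thus $\|f\|_*=1$ and $P(T)f\approx0$. The relation $\approx$ is preserved by $T$, $S_m$, $D_m$, and by multiplication by a bounded function.

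\subsection{An approximate period}\label{sub:period}

For exact recurrences it is classical to show that the characteristic roots are roots of unity by comparing $f(n)$ with $f(pn)$ (cf.\ \cite{Sa,HM}, and \cite{Ka83,IK} for approximate recurrences). We carry out this comparison modulo $\approx$.

\begin{Lemma}\label{lem:period}
There is $q\in\N$ such that $T^qf\approx f$.
\end{Lemma}

\begin{proof}
Let $V$ be the vector space of all functions $\N\to\C$ modulo $\approx$. For $z\in\C$ let $V_z$ be the subspace of elements annihilated by some power of $T-z$. The sum of the spaces $V_z$ is direct. Since $f\not\approx0$ and $P(T)f\approx0$, there is a non-empty set $Z$ of roots of $P$ such that, in $V$,
\[
f=\sum_{z\in Z}f_z,\qquad f_z\ne0,\qquad (T-z)^kf_z=0.
\]
As $P(0)\neq0$, we have $0\notin Z$.

Choose a prime $p$ such that no quotient of two distinct elements of $Z$ is a $p^2$-th root of unity. Only finitely many primes fail this condition. Let $\phi$ be the indicator function of the integers not divisible by $p$, and let $\psi$ be that of the integers divisible by $p$ but not by $p^2$. Multiplicativity gives
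\begin{equation}\label{eq:mult}
\psi f=f(p)\,S_p(\phi f).
\end{equation}

We first examine the left side of \eqref{eq:mult}. Write $\psi=\sum_{\zeta^{p^2}=1}c_\zeta e_\zeta$ with $e_\zeta(n)=\zeta^{-n}$. The coefficient $c_1$ is the mean of $\psi$, so it is non-zero. The identity $(T-\zeta z)(e_\zeta u)=\zeta e_\zeta\,(T-z)u$ shows that multiplication by $e_\zeta$ maps $V_z$ into $V_{\zeta z}$. By the choice of $p$, the component of $\psi f$ in $V_z$ is therefore $c_1f_z\ne0$ for every $z\in Z$.

Now let $R(X):=\prod_{z\in Z}(X-z^p)^k$, so that $R(T^p)f\approx0$. Multiplication by $\phi$ commutes with $T^p$. Hence \eqref{eq:relations} and \eqref{eq:mult} give
\[
R(T^{p^2})(\psi f)=f(p)\,S_p\big(\phi\,R(T^p)f\big)\approx0.
\]
Taking components, we get $R(T^{p^2})f_z=0$ for every $z\in Z$. If $R(z^{p^2})\neq0$, then $R(X^{p^2})$ and $(X-z)^k$ would be coprime polynomials annihilating $f_z\ne0$, which is impossible. So $R(z^{p^2})=0$.

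This says that $w\mapsto w^p$ maps the finite set $\{z^p:z\in Z\}\subset\C\setminus\{0\}$ into itself. Consequently every element of $Z$ is a root of unity. Choose $q$ with $z^q=1$ for all $z\in Z$. Then $(1-T^q)^kf\approx0$.

It remains to lower the exponent. Suppose $(1-T^q)^jf\approx0$ with $j\ge2$, and put $v=(1-T^q)^{j-2}f$ and $u=(1-T^q)v$. Then $\|v\|_*\le2^{j-2}$ and $T^qu\approx u$. For every $J\in\N$,
\[
Ju\approx\sum_{l=0}^{J-1}T^{ql}u=v-T^{qJ}v,
\]
so $J\|u\|_*\le2\|v\|_*$. Thus $(1-T^q)^{j-1}f=u\approx0$, and the lemma follows by descending induction on $j$.
\end{proof}

\subsection{Profiles along residue classes}\label{sub:profiles}

\begin{Definition}
A function $u\colon\N\to\C$ is \emph{flat} if $Tu\approx u$.
\end{Definition}

The flat functions form a vector space, and by \eqref{eq:relations} this space is preserved by every $D_m$. A flat function is determined by its values on any one residue class.

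\begin{Lemma}\label{lem:flat}
If $u$ is flat and vanishes on a residue class $r+M\Z$, then $u\approx0$.
\end{Lemma}

\begin{proof}
For $0\le j<M$ we have
\[
1_{r+j+M\Z}\,u\approx1_{r+j+M\Z}\,T^ju=T^j(1_{r+M\Z}\,u)=0.
\]
Now sum over $j$.
\end{proof}

Fix $q$ as in Lemma \ref{lem:period}. For $m\in\N$ define the \emph{profile}
\[
U_m:=(1+T+\cdots+T^{q-1})\big(1_{m+q\Z}\,f\big),
\]
and put $U:=U_1$. Explicitly, $U_m(n)=f(n')$, where $n'$ is the largest integer with $n'\le n$ and $n'\equiv m\pmod q$. Note that $U_m$ depends only on the class of $m$ modulo $q$.

\begin{Lemma}\label{lem:profile}
For every $m\in\N$,
\begin{equation}\label{eq:profile}
U_m\approx f(m)\,D_mU.
\end{equation}
Moreover, $0<\|U\|_*<\infty$.
\end{Lemma}

\begin{proof}
Each $U_m$ is flat, since $(1-T)U_m=1_{m+q\Z}\,(1-T^q)f\approx0$. So both sides of \eqref{eq:profile} are flat. A positive integer $n\equiv m\pmod{qm^2}$ has the form $n=mb$ with $b\equiv1\pmod{qm}$. For such $n$,
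\[
U_m(n)=f(mb)=f(m)f(b)=f(m)U(b)=f(m)D_mU(n).
\]
Lemma \ref{lem:flat} now gives \eqref{eq:profile}.

Clearly $\|U\|_*\le q$. If $U\approx0$, then \eqref{eq:profile} gives $U_m\approx0$ for all $m$. But then $f=\sum_{m=1}^q1_{m+q\Z}\,U_m\approx0$, a contradiction.
\end{proof}

Next we compute the size of the dilates of $U$. The last part of the proof is a variant of Erd\H{o}s's theorem \cite{Er} that a monotone additive function is a multiple of the logarithm.

\begin{Lemma}\label{lem:size}
There is $\sigma\in\R$ such that $\|D_mU\|_*=m^{-\sigma}\|U\|_*$ for all $m\in\N$.
\end{Lemma}

\begin{proof}
Put
\[
\beta(m):=\frac{\|D_mU\|_*}{m^{1/\alpha}\|U\|_*},
\]
so that $\beta(1)=1$. If $m<m'$, then $x/m'\le x/m-1$ for large $x$. Hence \eqref{eq:Dnorm} shows that $\beta$ is non-increasing.

Let $a\in\N$ with $a\equiv1\pmod q$. Then \eqref{eq:profile} reads $U\approx f(a)D_aU$, and so
\[
|f(a)|\,a^{1/\alpha}\beta(a)=1.
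\]
In particular $\beta(a)>0$, and by monotonicity $\beta$ is positive everywhere. Applying $D_m$ gives $D_mU\approx f(a)D_{am}U$, and so $\beta(m)=|f(a)|\,a^{1/\alpha}\beta(am)$. Therefore
\begin{equation}\label{eq:beta}
\beta(am)=\beta(a)\beta(m)\qquad\text{for all $m\in\N$ and all }a\equiv1\pmod q.
\end{equation}

Define $\kappa\ge0$ by $\beta(q+1)=(q+1)^{-\kappa}$. Placing $n$ between consecutive powers of $q+1$ gives $\beta(n)\asymp n^{-\kappa}$. If $a\equiv1\pmod q$, then $\beta(a)^j=\beta(a^j)\asymp a^{-j\kappa}$ uniformly in $j$, so $\beta(a)=a^{-\kappa}$. Placing $n$ between consecutive elements of $1+q\Z$ now gives $\beta(n)\sim n^{-\kappa}$ as $n\to\infty$. Letting $a\to\infty$ in \eqref{eq:beta}, we obtain $\beta(m)=m^{-\kappa}$ for every $m$. The lemma follows with $\sigma=\kappa-1/\alpha$.
\end{proof}

\subsection{A proof of Theorem \ref{thm:A}}\label{sub:proofA}

Theorem \ref{thm:A} is contained in the following statement.

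\begin{Proposition}\label{prop:structure}
Let $q$ and $\sigma$ be as in Lemmas \ref{lem:period} and \ref{lem:size}. Then $f(n)=n^\sigma g(n)F(n)$ for all $n\in\N$, where $g$ is completely multiplicative with $|g|=1$, and $F$ is multiplicative with period $q$.
\end{Proposition}

\begin{proof}
Call $c\in\C\setminus\{0\}$ a \emph{multiplier} of $r\in\Q_{>0}$ if there are $m,m'\in\N$ with
\[
r=m/m'\qquad\text{and}\qquad D_{m'}U\approx c\,D_mU.
\]
A rational number has at most one multiplier. Indeed, suppose also that $r=l/l'$ and $D_{l'}U\approx c'D_lU$. Then
\[
c\,D_{ml}U\approx D_{m'l}U=D_{ml'}U\approx c'D_{ml}U,
\]
and $D_{ml}U\not\approx0$ by Lemmas \ref{lem:profile} and \ref{lem:size}. So $c=c'$.

Let $\Gamma$ be the set of positive rationals $r$ that have a multiplier, and denote it by $c(r)$. Clearly $1\in\Gamma$, and $\Gamma$ is closed under inversion. For arbitrary $m,m',l,l'$, the relations $D_{m'}U\approx cD_mU$ and $D_{l'}U\approx c'D_lU$ imply
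\[
D_{m'l'}U\approx c\,D_{ml'}U\approx cc'D_{ml}U.
\]
Hence $\Gamma$ is a subgroup of $\Q_{>0}$, and $r\mapsto c(r)$ is a homomorphism on it. By Lemma \ref{lem:size} we have $|c(r)|=r^\sigma$. Since the unit circle is a divisible group, $r\mapsto c(r)r^{-\sigma}$ extends to a homomorphism $g$ from $\Q_{>0}$ to the unit circle.

Define the multiplicative function $F(n):=f(n)/(n^\sigma g(n))$, and let $m\equiv m'\pmod q$. Since $U_m=U_{m'}$, relation \eqref{eq:profile} gives
\[
f(m)D_mU\approx f(m')D_{m'}U.
\]
Thus either $f(m)=f(m')=0$, or both values are non-zero and $f(m)/f(m')$ is the multiplier of $m/m'$. In the second case
\[
\frac{f(m)}{f(m')}=\frac{m^\sigma g(m)}{(m')^\sigma g(m')}.
\]
In both cases $F(m)=F(m')$.
\end{proof}

The following example is an instance of a construction of Matom\"aki, Radziwi{\l}{\l} and Tao \cite{MRT}. It shows that $g$ cannot in general be taken to be $n^{it}$.

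\begin{Example}\label{ex:MRT}
We define a completely multiplicative function $g$ recursively. Let $g(2)=g(3)=1$, $g(5)=-1$ and $y_1=5$. Suppose $g(p)$ has been defined for $p\le y_j$. By Kronecker's theorem there is $t_j\in\R$ with $|g(p)-p^{it_j}|\le y_j^{-2}$ for all these primes. Put $y_{j+1}=2y_j+t_j^2$, and let $g(p)=p^{it_j}$ for $y_j<p\le y_{j+1}$. At $x=y_{j+1}$ we have
\[
\sum_{n\le x}|g(n)-n^{it_j}|\le\frac x{y_j},\qquad
\sum_{2\le n\le x}|n^{it_j}-(n-1)^{it_j}|\le\sqrt x\log x.
\]
So $g$ satisfies \eqref{eq:liminf} with $\alpha=1$ and $P(X)=1-X$.

However, $g$ is not elementary. If $g=n^sF$ with $F$ of period $q$, then $F(m)F(q)=F(mq)=F(q)\ne0$ for all $m$, so $F\equiv1$. Then $2^s=3^s=1$ forces $s=0$, contradicting $g(5)=-1$.
\end{Example}

\section{The dichotomy theorem}\label{sec:dichotomy}

To pass from Theorem \ref{thm:A} to Theorem \ref{thm:B} we must identify $g$ on the progression $1+q\Z$. This is done in Subsection \ref{sub:unimodular}, and the proof is completed in Subsection \ref{sub:proofB}.

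\subsection{The special case of unimodular functions}\label{sub:unimodular}

For $q=1$ the next proposition is a logarithmic form of the unimodular case of Klurman's theorem. We follow his strategy \cite{Kl} of first reducing to a pretentious function by means of Tao's theorem.

\begin{Proposition}\label{prop:unimodular}
Let $g$ be completely multiplicative with $|g|=1$, let $q\in\N$, and put $I:=1_{1+q\Z}$. If
\[
\big\|I\cdot\big(g(\cdot+q)-g\big)\big\|_{\log}=0,
\]
then there is $t\in\R$ such that $g(a)=a^{it}$ for all $a\in\N$ with $a\equiv1\pmod q$.
\end{Proposition}

\begin{proof}
The hypothesis gives
\[
\sum_{1<n\le x}\frac{g(qn+1)\overline{g(qn+q+1)}}n=(1+o(1))\log x.
\]
By Theorem \ref{thm:tao} and Lemma \ref{lem:fixed}, there are $t\in\R$ and a Dirichlet character $\chi$, of modulus $r$ say, such that $h(n):=g(n)n^{-it}$ satisfies $\D(h,\chi;\infty)<\infty$. Since $(n+q)^{-it}-n^{-it}\to0$, the function $h$ inherits the hypothesis on $g$. By the triangle inequality,
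\begin{equation}\label{eq:hshift}
\big\|I\cdot\big(h(\cdot+d)-h\big)\big\|_{\log}=0\qquad\text{for every }d\in q\N.
\end{equation}
Fix $a\equiv1\pmod q$. We have to show that $h(a)=1$.

Let $y\ge\max(a,r,2)$. Factor $h=GH$ into completely multiplicative functions of modulus one, where $G(p)=h(p)$ for $p\le y$ and $G(p)=\chi(p)$ for $p>y$. For $p>r$ write $h(p)\overline{\chi(p)}=e^{i\theta_p}$ with $|\theta_p|\le\pi$. The finiteness of $\D(h,\chi;\infty)$ means that $\sum_{p>r}\theta_p^2/p<\infty$.

We have $H=e^{iw}$, where $w$ is additive, $w(p^j)=j\theta_p$ for $p>y$, and $w(p^j)=0$ for $p\le y$. With $M_x$ as in \eqref{eq:TK},
\[
\sum_{n\le x}|H(n+d)-H(n)|\le2\sum_{n\le x+d}|w(n)-M_{x+d}|.
\]
So \eqref{eq:TK} and the Cauchy--Schwarz inequality give, for every $d\in\N$,
\[
\|H(\cdot+d)-H\|_{\log}\le\delta_y:=C'\Big(\sum_{p>y}\frac{\theta_p^2}p\Big)^{1/2},
\]
with $C'$ absolute. The bound $\delta_y$ is independent of $d$ and tends to $0$ as $y\to\infty$. Since $G=h\overline H$, this estimate and \eqref{eq:hshift} yield
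\begin{equation}\label{eq:Gshift}
\big\|I\cdot\big(G(\cdot+d)-G\big)\big\|_{\log}\le\delta_y\qquad\text{for every }d\in q\N.
\end{equation}

Next we approximate $G$ by a periodic function. Let $Q=\prod_{p\le y}p$ and $J\in\N$. Suppose $p^J\nmid n$ for all $p\le y$. Then $n=bn'$ with $b\mid Q^{J-1}$ and $\gcd(n',Q)=1$, and $G(n)=h(b)\chi(n')$. The class of $n$ modulo $rQ^J$ determines both $b$ and the class of $n'$ modulo $r$, and therefore determines $G(n)$. The remaining $n$ form a periodic set of density at most $\sum_{p\le y}p^{-J}$. Taking $J$ large, we obtain a periodic function $R$ with $\|G-R\|_{\log}\le1/y$.

Let $qM$ be a period of $R$. The average $\frac1M\sum_{j=1}^MR(n+jq)$ takes the same value $c$ at all $n\equiv1\pmod q$. Averaging \eqref{eq:Gshift} over $d=q,2q,\ldots,Mq$ therefore gives
\[
\|I\cdot(G-c)\|_{\log}\le\delta_y+1/y.
\]
Finally, $G(an)=h(a)G(n)$ and $I(an)=I(n)$ for all $n$. Hence
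\[
\frac{|h(a)-1|}q=\big\|I\cdot\big(G(a\,\cdot)-G\big)\big\|_{\log}
\le(a+1)\,\|I\cdot(G-c)\|_{\log}\le(a+1)(\delta_y+1/y).
\]
Letting $y\to\infty$ gives $h(a)=1$.
\end{proof}

\subsection{A proof of Theorem \ref{thm:B}}\label{sub:proofB}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Assume that (i) fails. Then there is $c>0$ such that
\begin{equation}\label{eq:large}
\|f\|_x\ge c\|n^\gamma\|_x\qquad\text{for arbitrarily large }x.
\end{equation}
Write $P(X)=X^dP_1(X)$ with $P_1(0)\ne0$. Note that $\|P_1(T)f\|_x=\|P(T)f\|_{x+d}$.

\medskip\noindent\emph{Step 1: a sequence of good scales.}
Fix distinct primes $p_1,\ldots,p_d$. By the Chinese remainder theorem, the integers $y$ with $y+j\equiv p_j\pmod{p_j^2}$ for $1\le j\le d$ form a residue class (all of $\Z$ if $d=0$). For large $y$ in this class and $1\le j\le d$,
\[
|f(y+j)|=|f(p_j)|\,\Big|f\Big(\frac{y+j}{p_j}\Big)\Big|\le|f(p_j)|\,\|f\|_y,
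\]
and so $\|f\|_{y+d}\ll\|f\|_y$.

Given $x$ as in \eqref{eq:large}, let $y$ be the least element of the class with $y\ge x$. Then $y-x=O(1)$, and Lemma \ref{lem:norms}(b) gives $\|n^\gamma\|_{y+d}\ll\|n^\gamma\|_x\ll\|f\|_y$. By \eqref{eq:lim} we conclude that $\|P_1(T)f\|_y=o(\|f\|_y)$ along these $y$.

\medskip\noindent\emph{Step 2: all scales are good.}
By Step 1, Theorem \ref{thm:A} applies to $P_1$. So $|f(n)|n^{-\sigma}$ is periodic for some $\sigma\in\R$, and $\sigma$ is determined by this property. Since $P_1(T)f(1)=P_1(0)\ne0$, Step 1 also shows that $\|f\|_x$ is unbounded. By Lemma \ref{lem:norms}(b),
\begin{equation}\label{eq:regular}
\|f\|_x\asymp\|n^\sigma\|_x\to\infty.
\end{equation}
If $\sigma<\gamma$, then $\|n^\gamma\|_x\to\infty$, and Lemma \ref{lem:norms}(a) gives $\|n^\sigma\|_x=o(\|n^\gamma\|_x)$, contrary to \eqref{eq:large}. Thus $\sigma\ge\gamma$. It follows that $\|f\|_{x+d}+\|n^\gamma\|_{x+d}\ll\|f\|_x$, and \eqref{eq:lim} becomes
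\begin{equation}\label{eq:all}
\|P(T)f\|_x\le\|P_1(T)f\|_x=o(\|f\|_x)\qquad(x\to\infty).
\end{equation}

\medskip\noindent\emph{Step 3: identification of $f$.}
By \eqref{eq:all} we may apply the results of Section \ref{sec:structure} to $P_1$ with $x_i=i$. Let $q$, $U$, $U_m$ and $g$ be the objects constructed there. By \eqref{eq:regular}, the relation $u\approx v$ now means $\|u-v\|_x=o(\|n^\sigma\|_x)$. In particular, by Lemma \ref{lem:norms}(a), every function that is $O(n^{\sigma-1})$ is $\approx0$.

Proposition \ref{prop:structure} gives $f(n)=n^\sigma g(n)$ for $n\equiv1\pmod q$. For such $n>q$,
\[
f(n)-f(n-q)=n^\sigma\big(g(n)-g(n-q)\big)+O(n^{\sigma-1}).
\]
Since $T^qf\approx f$, we get $n^\sigma1_{1+q\Z}\,(g-T^qg)\approx0$. By Lemma \ref{lem:norms}(c), $g$ satisfies the hypothesis of Proposition \ref{prop:unimodular}. Hence there is $s=\sigma+it$ such that $f(a)=a^s$ for all $a\equiv1\pmod q$.

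From the explicit description of $U$ we obtain
\[
U(n)=n^s+O(n^{\sigma-1}),\qquad D_mU(n)=m^{-s}n^s+O_m(n^{\sigma-1}).
\]
So $D_mU\approx m^{-s}U$, and \eqref{eq:profile} becomes
\[
U_m\approx f(m)m^{-s}\,U.
\]
The left side depends only on $m$ modulo $q$, and $U\not\approx0$. Therefore $F(m):=f(m)m^{-s}$ has period $q$.

Finally, for $n>\deg P$,
\[
P(T)f(n)=n^s\,P(T)F(n)+O(n^{\sigma-1}).
\]
The function $P(T)F$ is periodic in this range. If it did not vanish there, parts (a) and (b) of Lemma \ref{lem:norms} would give $\|P(T)f\|_x\gg\|n^\sigma\|_x$, contradicting \eqref{eq:regular} and \eqref{eq:all}. This proves (ii).
\end{proof}

\section{Applications to approximate recurrences}\label{sec:applications}

We prove Corollary \ref{cor:D} first, since it supplies the main part of Corollary \ref{cor:C}.

\subsection{Recurrences with convergent coefficients}

\begin{proof}[Proof of Corollary \ref{cor:D}]
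Put
\[
u(n):=\sum_{j=0}^ka_j(n)f(n+j),\qquad \tilde f(n):=nf(n),\qquad \tilde P(X):=\sum_{j=0}^ka_jX^{k-j}.
\]
The function $\tilde f$ is multiplicative. For $n\in\N$,
\[
\tilde P(T)\tilde f(n+k)=\sum_{j=0}^ka_j\tilde f(n+j)=nu(n)+\sum_{j=0}^k\varepsilon_j(n)\tilde f(n+j),
\]
where $\varepsilon_j(n)=a_j-a_j(n)\,n/(n+j)\to0$. Since $u$ is $\alpha$-null and $\|n\|_x\to\infty$, parts (a) and (d) of Lemma \ref{lem:norms} give
\[
\|\tilde P(T)\tilde f\|_x=o\big(\|\tilde f\|_x+\|n\|_x\big).
\]
Apply Theorem \ref{thm:B} with $\gamma=1$. In case (i), $f$ is $\alpha$-null by Lemma \ref{lem:norms}(d). In case (ii), $\tilde f(n)=n^{s+1}F(n)$ with $\operatorname{Re}s\ge0$ and $F$ periodic, and $P(E)F(n)=\tilde P(T)F(n+k)=0$ for all $n\in\N$.
\end{proof}

\subsection{K\'atai's conjecture}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By Corollary \ref{cor:D}, each of the two conditions implies that $f(n)=n^sF(n)$ with $F$ periodic and $\operatorname{Re}s\ge0$. It remains to show that, for such $f$, the function $P(E)f$ is $\alpha$-null if and only if $\operatorname{Re}s<\mu$, where $\mu:=\mu_P(F)$.

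Write $P(X)=\sum_ja_jX^j$ and $F(n)=\sum_\zeta c_\zeta\zeta^n$ with all $c_\zeta\neq0$. Set
\[
b_l(\zeta):=\sum_ja_jj^l\zeta^j=\Big(\Big(X\frac{d}{dX}\Big)^lP\Big)(\zeta).
\]
This number is zero when $l$ is less than the order of vanishing of $P$ at $\zeta$, and non-zero when $l$ equals that order. Expanding $(n+j)^s=n^s(1+j/n)^s$ by the binomial series, we find that
\[
P(E)f(n)=n^{s-\mu}\Big(\binom s\mu K(n)+O(1/n)\Big),\qquad K(n):=\sum_\zeta c_\zeta b_\mu(\zeta)\zeta^n.
\]
The function $K$ is periodic, and by the definition of $\mu$ it is not identically zero.

If $\operatorname{Re}s<\mu$, then $P(E)f(n)\to0$, so $P(E)f$ is $\alpha$-null. If $\operatorname{Re}s\ge\mu$, then $\binom s\mu\ne0$. In that case $|P(E)f(n)|\gg1$ for all large $n$ in some residue class, so $P(E)f$ is not $\alpha$-null.

Conjecture \ref{conj} follows, because $0\le\operatorname{Re}s<\mu$ implies both $P(E)F=0$ and $\operatorname{Re}s<\deg P$.
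\end{proof}

\begin{Remark}
For $\alpha<\infty$, Corollaries \ref{cor:C} and \ref{cor:D} remain true if ``$u$ is $\alpha$-null'' is replaced throughout by $\sum_{n\le x}|u(n)|^\alpha/n=o(\log x)$. This condition says that $\|n^{-1/\alpha}u\|_x=o(\|n^{-1/\alpha}\|_x)$, so the same proofs apply with $\tilde f(n)=n^{-1/\alpha}f(n)$ and $\gamma=-1/\alpha$.
\end{Remark}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:fixed}]
In this proof $\zeta$ denotes the Riemann zeta function. The Euler product and Mertens' estimates give, uniformly for $\tau\in\R$ and $x\ge3$,
\[
\D(1,n^{i\tau};x)^2=\log\log x-\log\Big|\zeta\Big(1+\frac1{\log x}+i\tau\Big)\Big|+O(1).
\]
By the Vinogradov--Korobov bound (see \cite{Fo}) and the simplicity of the pole at $1$, we have
\[
\zeta(b+i\tau)\ll|\tau|^{-1}+\log^{2/3}(|\tau|+2)\qquad(1\le b\le2,\ \tau\ne0).
\]
Consequently, for each $B>0$ and all sufficiently large $x$,
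\begin{equation}\label{eq:repulsion}
|\tau|\le x^3\ \text{ and }\ \D(1,n^{i\tau};x)\le B\qquad\Longrightarrow\qquad|\tau|\ll_B\frac1{\log x}.
\end{equation}

Let $\ell=\lfloor A\rfloor!$. Then $\chi_x(p)^\ell=1$ for all $p>A$, and so $\D(g^\ell,n^{i\ell t_x};x)=O(1)$. Using this at the scales $x$ and $x^2$, together with the triangle inequality, we obtain
\[
\D\big(1,n^{i\ell(t_{x^2}-t_x)};x\big)=O(1).
\]
Since $\ell\,|t_{x^2}-t_x|\le x^3$ for large $x$, implication \eqref{eq:repulsion} gives $|t_{x^2}-t_x|\ll1/\log x$.

Put $y_j=2^{2^j}$. The sequence $t_{y_j}$ converges to some $t\in\R$, and $|t-t_{y_j}|\ll1/\log y_j$. Hence
\[
\D(n^{it},n^{it_{y_j}};y_j)^2\le|t-t_{y_j}|\sum_{p\le y_j}\frac{\log p}p=O(1).
\]
There are only finitely many characters of modulus at most $A$, so one character $\chi$ equals $\chi_{y_j}$ for infinitely many $j$. For these $j$ the triangle inequality gives $\D(g,\chi n^{it};y_j)=O(1)$. Letting $j\to\infty$ completes the proof.
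\end{proof}

\end{document}
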